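# Constructing Optimum Boolean Formulas Faster than by Exhaustive Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of constructing a smallest formula for a Boolean function given by its truth table of length $N$. Exhaustive search solves it in time $2^{(1+o(1))N}$. Whether such a search, known as *perebor*, can be avoided in Boolean minimization has been asked since the 1950s. For formulas, the known exponential savings need either non-uniform circuits, of size $2^{4N/5+o(N)}$, or an oracle for the decision version of the problem.

We present a deterministic algorithm that constructs a size-optimum De Morgan formula in time $O(2^{3N/4})$, without advice or oracle. We also construct depth-optimum circuits within this time. More generally, we obtain an exponential saving over every finite basis containing AND and OR, and for every size bound that is a constant fraction of the worst-case size. The algorithms rest on a structure theorem that splits an optimum formula into two parts which can be enumerated separately.

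**Keywords:** formula minimization, perebor, exact exponential algorithms, depth optimization

## 1. Introduction

Let $f\colon\{0,1\}^n\to\{0,1\}$ be given by its truth table of length $N=2^n$. We want to construct a formula for $f$ with as few leaves as possible. The decision version of this task is called the *Minimum Formula Size Problem* (MFSP). Our main interest is in De Morgan formulas, which consist of two-input AND and OR gates with literals at the leaves. All logarithms are binary.

Every such function has a formula with $(1+o(1))N/\log n$ leaves, and a formula can be described by $\log n+O(1)$ bits per leaf. Trying all candidates therefore takes time $2^{(1+o(1))N}$. The *perebor conjecture* asserts that exhaustive search is essentially unavoidable for minimization problems of this kind. For formulas, it leads to the following question.

> Is there an $\varepsilon>0$ and an algorithm that solves formula minimization in time $O(2^{(1-\varepsilon)N})$?

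We show that the answer is yes.

### 1.1. Previous Work

The worst-case formula size $(1+o(1))N/\log n$ was determined by Riordan and Shannon [15] and Lupanov [12]. The question of perebor goes back to Yablonski [18]; see Trakhtenbrot [17] for its history. The classical exact method tabulates optimum formulas for all $2^N$ functions; see Knuth [10].

Ilango [8] studied the perebor conjectures for the decision and search versions of MFSP. Given an oracle for the decision version, he finds an optimum formula in randomized time $O(2^{0.67N})$. He later showed that MFSP has no polynomial-time algorithm under the Exponential Time Hypothesis [9].

Mazor and Pass [13] and Hirahara, Ilango and Williams [7] refuted *non-uniform* perebor conjectures. Applied to formula minimization, the general result of [7] gives circuits of size $2^{4N/5+o(N)}$. These circuits contain a data structure for function inversion whose construction again requires an exhaustive search. To our knowledge, no uniform algorithm with running time $O(2^{(1-\varepsilon)N})$ was known.

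Faster exact algorithms exist for special functions. Brenner, Hermann and Silvanus [3] construct delay-optimum circuits for generalized AND-OR paths. Their structure theorem shows that the two sub-circuits of a suitable optimum formula divide the prime implicants between them. Partial solutions can thus be indexed by subsets, and a table over these subsets replaces the pairwise combination of all partial solutions.

We will need to find a disjoint pair in two lists of sets, which is the *Orthogonal Vectors* problem. Subquadratic algorithms in logarithmic dimension are due to Abboud, Williams and Yu [1] and to Chan and Williams [4]. For very low dimension, sparse decompositions of the disjointness matrix were developed by Fomin et al. [6], Nederlof and Węgrzycki [14], Dürr et al. [5], and Alman and Li [2]; see also Ye [19].

### 1.2. Our Contributions

We carry the approach of [3] over from AND-OR paths to arbitrary functions. Instead of cutting an optimum formula at its output gate, we cut it at a balanced edge, as in Spira's depth reduction [16]. The two parts then divide the positions of the truth table between them. Each part has at most two thirds of the worst-case size, so the candidates for each part can be listed separately. Whether two candidates fit together depends on only $O(N)$ bits, which allows us to join the lists without trying all pairs.

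This gives three deterministic algorithms.

- For De Morgan formulas, we construct a size-optimum formula in time $O(2^{3N/4})$ (Theorem 5.4). This disproves the perebor conjecture for formulas in the form stated above. It also improves on the non-uniform exponent $4/5$.
- For every finite basis containing AND and OR, and every fixed $\kappa>0$, we search the formulas with at most $\kappa N/\log n$ leaves in time $O(2^{(\kappa-\varepsilon)N})$ for some $\varepsilon>0$ (Theorem 4.3). Enumeration takes time $2^{(\kappa+o(1))N}$.
- We construct a depth-optimum circuit over AND, OR and free negations in time $O(2^{3N/4})$ (Theorem 6.1).

Only the second result uses the Chan–Williams algorithm. For the other two, we prove an unbalanced version of the covering method of [6, 14, 5] with explicit exponents.

Section 2 fixes the notation and the worst-case bounds. Section 3 contains the structure theorem, and Section 4 derives the general algorithm. Section 5 improves it for De Morgan formulas, and Section 6 treats depth.

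## 2. Preliminaries

### 2.1. Boolean Functions and Formulas

A *basis* $\Omega$ is a fixed finite set of gate types with fan-in between $2$ and $r$ that contains the two-input AND and OR. The *De Morgan basis* consists of these two gates only. Another example is the set of all two-input gates. Free NOT gates are covered by adding to $\Omega$ the variants of its gates with negated inputs and outputs.

A *formula* over $\Omega$ is a rooted tree with gates from $\Omega$ at its inner vertices and literals at its leaves. Its *size* is its number of leaves, and its *depth* is the largest number of gates on a path. We write $L_\Omega(f)$ for the minimum size of a formula realizing $f$.

> **Size Optimization Problem for Formulas over $\Omega$**
>
> *Instance:* The truth table of a function $f\colon\{0,1\}^n\to\{0,1\}$.
>
> *Task:* Compute a formula over $\Omega$ for $f$ of size $L_\Omega(f)$.

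Running times refer to a random-access machine. We assume throughout that $n$ is large, since finitely many $n$ can be handled by exhaustive search.

**Observation 2.1.** There is a constant $c=c(\Omega)$ such that there are at most $(cn)^j$ formulas of size at most $j$. For $j\le N$, they can be listed with their truth tables in time $(cn)^jN^{O(1)}$.

Indeed, there are $2^{O(j)}$ choices for the tree and its gates, and $2n$ choices for each leaf.

The *weight* of a formula of depth $d$ is $2^d$. A De Morgan formula has at most as many leaves as its weight. The next statement is Kraft's inequality.

**Observation 2.2.** The conjunction or disjunction of De Morgan formulas of total weight $w$ can be realized with depth at most $\lceil\log w\rceil$, using each formula once.

### 2.2. Worst-Case Size and Depth

We need the worst-case bounds with the exact leading constant. The size bound is due to Lupanov [12], and the sharp depth bound to Lozhkin [11]. We include a proof along their lines, which also shows that the formula can be constructed efficiently.

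**Lemma 2.3.** There are integers $W=W(n)=(1+o(1))N/\log n$ such that, for every $f$, one can construct in time $N^{O(1)}$ a De Morgan formula for $f$ of size at most $W$ and depth at most $\lceil\log W\rceil$.

*Proof.* Let $\ell=\log n$, and let $w$ be the power of two with $\ell^2\le w<2\ell^2$. Put
$$a=\lceil4\log\ell\rceil,\quad p=\lfloor\ell-5\log\ell\rfloor,\quad h=4\lceil\ell\rceil,\quad B=w-h,\quad R=2^h-n^3.$$

Partition $\{0,1\}^a$ into $\lceil2^a/p\rceil$ *strips* of at most $p$ points. Group the strips into as few *pages* of at most $B$ strips as possible. Let $\varphi_1,\dots,\varphi_m$ be the indicator functions of all subsets of strips. Then $m\le2^{a+p}\le2n/\ell$.

Write an input as $x=(u,v,y)$ with $u\in\{0,1\}^a$ and $v\in\{0,1\}^m$, and read the remaining bits $y$ as an integer. The sets
$$X_e=\{x : v_i=\varphi_i(u)\oplus e_i\text{ for all }i\},\qquad e\in\{0,1\}^m,$$
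partition the cube. On $X_e$, each $\varphi_i(u)$ equals a literal.

Divide the range of $y$ into as few intervals of at most $R$ integers as possible. A *cell* is the set of all $x\in X_e$ with $u\in P$ and $y\in J$, where $e$, the page $P$ and the interval $J$ are fixed.

Consider a cell and some $j\in J$. On the part of the cell with $y=j$, the function $f$ depends only on $u\in P$. It is therefore a disjunction of one $\varphi_i$ for each strip of $P$, that is, a disjunction $Y_j$ of at most $B$ literals. Let $Y'_j$ be the disjunction of $h$ literals which states that $y$ and $j$ differ in their last $h$ bits. For $y\in J$, it vanishes exactly if $y=j$. Hence, if $S$ is the indicator of the cell, then
$$S\wedge\bigwedge_{j\in J}(Y'_j\vee Y_j)\tag{1}$$
equals $f$ on the cell and $0$ elsewhere.

The indicator $S$ is the conjunction of two disjunctive normal forms, one for $(u,v)$ and one for $y\in J$. Each has at most $2n$ terms of at most $n$ literals. So $S$ can be realized with weight at most $16n^2\le n^3$. Each clause in (1) has at most $w$ literals. As $n^3+Rw\le2^hw$, Observation 2.2 realizes (1) with weight at most $2^hw$.

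Let $W$ be $2^hw$ times the number of cells. Both $2^a/(pB)$ and $2^{n-a-m}/R$ tend to infinity, so
$$W=(1+o(1))\,2^hw\cdot2^m\cdot\frac{2^a}{pB}\cdot\frac{2^{n-a-m}}{R}=(1+o(1))\frac N{\log n}.$$
By Observation 2.2, the disjunction of the formulas (1) over all cells has the required size and depth. ∎

## 3. Structure Theorem

Cutting an edge of a formula leaves a sub-formula below the cut and a formula with a missing input above it. We first describe how these two parts interact.

**Definition 3.1.** A *context* $C$ is a formula in which exactly one leaf is a special symbol $\square$. This leaf does not count toward its size. We write $C(x,b)$ for the value of $C$ on input $x$ with $\square=b$, and $C[G]$ for the formula obtained by substituting a formula $G$ for $\square$.

The context $C$ is *admissible* for $f$ if $f(x)\in\{C(x,0),C(x,1)\}$ for all $x$. Its *care set* is
$$K(C)=\{x : C(x,0)\ne C(x,1)\}.$$
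For $x\in K(C)$, let $\pi_C(x)$ be the unique bit $b$ with $C(x,b)=f(x)$. A formula $G$ *matches* $C$ if $G(x)=\pi_C(x)$ for all $x\in K(C)$. The *error set* of $G$ is
$$D(G)=\{x : G(x)\ne f(x)\}.$$

Thus an admissible context settles the positions outside its care set and leaves the others to the sub-formula.

**Lemma 3.2.** The formula $C[G]$ realizes $f$ if and only if $C$ is admissible and $G$ matches $C$. Over the De Morgan basis, $G$ matches $C$ if and only if $K(C)\cap D(G)=\emptyset$.

*Proof.* For $x\notin K(C)$, the value of $C[G]$ does not depend on $G$. It equals $f(x)$ exactly if the admissibility condition holds at $x$. For $x\in K(C)$, that condition always holds, and the value equals $f(x)$ exactly if $G(x)=\pi_C(x)$.

Over the De Morgan basis, $C(x,b)$ is monotone in $b$. On $K(C)$ we thus have $C(x,b)=b$, and hence $\pi_C=f$. ∎

From now on, let $\gamma=1/(r+1)$. For integers $s\ge j$, let $\mathcal C_{s,j}$ be the set of admissible contexts of size at most $s-j$. Let $\mathcal G_j$ be the set of formulas of size at most $j$.

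**Theorem 3.3 (Structure theorem).** Let $s\ge3$. We have $L_\Omega(f)\le s$ if and only if there is an integer $j$ with
$$\gamma s\le j\le(1-\gamma)s$$
such that some $G\in\mathcal G_j$ matches some $C\in\mathcal C_{s,j}$. For every such pair, $C[G]$ is a formula for $f$ of size at most $s$.

*Proof.* The last statement follows from Lemma 3.2 and gives one direction. For the other, let $F$ be a formula for $f$ of size at most $s$.

**Case 1:** $F$ has size at most $(1-\gamma)s$. Take $C=\square$, $G=F$ and $j=\lfloor(1-\gamma)s\rfloor$. Since $(1-2\gamma)s\ge1$, we have $j\ge\gamma s$.

**Case 2:** $F$ has size greater than $(1-\gamma)s$. Starting at the output, repeatedly move to a largest child. Stop at the first sub-formula $G$ of size at most $(1-\gamma)s$, and let $j$ be its size. Its parent has size greater than $(1-\gamma)s$ and at most $r$ children, so
$$j>(1-\gamma)s/r=\gamma s.$$
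Replacing $G$ by $\square$ gives a context $C$ of size at most $s-j$. By Lemma 3.2, $C$ is admissible and $G$ matches it. ∎

Lemma 2.3 and Theorem 3.3 together bound the lengths of the two lists.

**Corollary 3.4.** Fix $\kappa>0$, and let $s\le(\kappa+o(1))N/\log n$ and $\beta=j/s$. Then
$$|\mathcal C_{s,j}|\le2^{((1-\beta)\kappa+o(1))N}\qquad\text{and}\qquad|\mathcal G_j|\le2^{(\beta\kappa+o(1))N}.$$
Each list can be computed within the time given by its bound. The value $\kappa=1$ covers all $s\le W$, and $L_\Omega(f)\le W$ holds for every $f$.

*Proof.* A context in $\mathcal C_{s,j}$ is a formula with at most $s-j+1$ leaves on $n+1$ variables. Admissibility can be tested in time $N^{O(1)}$. Now apply Observation 2.1, using $\log(cn)=(1+o(1))\log n$. The last statement is Lemma 2.3. ∎

## 4. General Algorithm

Theorem 3.3 suggests the following procedure.

**Algorithm 4.1.** *Input:* the truth table of $f$ and a size bound $S$.

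1. If $f$ has a formula of size at most $\min\{2,S\}$, return a smallest one.
2. For $s=3,\dots,S$ in increasing order, and for every integer $j\in[\gamma s,(1-\gamma)s]$:
   - compute $\mathcal C_{s,j}$ and $\mathcal G_j$;
   - search for a matching pair $(C,G)$, and return $C[G]$ if there is one.
3. Report that $L_\Omega(f)>S$.

By Theorem 3.3, any formula returned is size-optimum, and step 3 is reached only if its report is correct. It remains to implement the search for a matching pair. The lists are exponentially long in $N$, while each entry is described by $O(N)$ bits. Hence the following result applies.

**Theorem 4.2 (Chan and Williams [4]).** For every constant $c$, there is a $\delta>0$ with the following property. Given two lists of at most $M$ vectors in $\{0,1\}^d$, where $d\le c\log M$, one can decide deterministically in time $O(M^{2-\delta})$ whether some vector of the first list is orthogonal to some vector of the second.

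**Theorem 4.3.** For every basis $\Omega$ and every $\kappa>0$, there is an $\varepsilon>0$ such that Algorithm 4.1 can be implemented in deterministic time $O(2^{(\kappa-\varepsilon)N})$ for $S\le(\kappa+o(1))N/\log n$. In particular, the Size Optimization Problem for Formulas over $\Omega$ can be solved in time $O(2^{(1-\varepsilon)N})$ for some $\varepsilon>0$.

*Proof.* There are only polynomially many pairs $(s,j)$, so consider one of them.

We use vectors indexed by the $2N$ pairs $(x,b)$. The vector of a context $C$ has a $1$ at $(x,b)$ if $x\in K(C)$ and $b\ne\pi_C(x)$. The vector of a formula $G$ has a $1$ at $(x,b)$ if $G(x)=b$. These vectors are orthogonal exactly if $G$ matches $C$.

Let $M=2^{\lfloor\gamma\kappa N\rfloor}$, and cut both lists into groups of at most $M$ vectors. We have $\gamma\le\beta\le1-\gamma$, so both bounds in Corollary 3.4 are at least $M$, up to a factor $2^{o(N)}$. The number of pairs of groups is therefore at most $2^{(\kappa+o(1))N}/M^2$.

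The dimension is $2N=O(\log M)$. Applying Theorem 4.2 to all pairs of groups thus takes time
$$2^{(\kappa+o(1))N}M^{-\delta}=2^{(\kappa-\delta\gamma\kappa+o(1))N}.$$
At the first success, we find the matching pair by trying all $M^2\le2^{2\kappa N/3}$ possibilities. Computing the lists takes time $2^{((1-\gamma)\kappa+o(1))N}$. All three exponents are smaller than $\kappa$.

For the last statement, take $S=W$ and $\kappa=1$. ∎

## 5. Improved Algorithm for De Morgan Formulas

Over the De Morgan basis, we have $\gamma=1/3$. By Lemma 3.2, we are looking for a care set and an error set that are disjoint. We will assign a limited number of keys to each set, so that two sets are disjoint exactly if they share a key. Since one list may be as long as the square of the other, the longer list must receive fewer keys per entry.

**Definition 5.1.** A *rectangle* of length $b$ is a pair $(\mathcal A,\mathcal B)$ of families of subsets of $\{1,\dots,b\}$ such that every member of $\mathcal A$ is disjoint from every member of $\mathcal B$.

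An *$(x,y)$-cover* of length $b$ is a collection of rectangles with two properties:

1. Every disjoint pair $(K,D)$ lies in $\mathcal A\times\mathcal B$ for some rectangle of the collection.
2. Every set belongs to $\mathcal A$ for at most $2^{xb}$ rectangles, and to $\mathcal B$ for at most $2^{yb}$ rectangles.

**Lemma 5.2.** Let $\eta=1/2000$. For some $b$, there is a $(\frac1{12}-\eta,\frac5{12}-\eta)$-cover of length $b$.

*Proof.* Put $x=\frac1{12}-2\eta$ and $y=\frac5{12}-2\eta$. We first construct a fractional cover and then round it.

Fix sizes $k=|K|$ and $d=|D|$ with $m:=b-k-d\ge0$. For a parameter $t\in[0,1]$, to be chosen later, let $a=\lfloor tm\rfloor$. For each set $Z$ of size $k+a$, take the rectangle
$$\bigl(\{K\subseteq Z : |K|=k\},\ \{D : D\cap Z=\emptyset,\ |D|=d\}\bigr),$$
and give it mass $1/\binom ma$.

Each disjoint pair of sizes $(k,d)$ lies in exactly $\binom ma$ of these rectangles, so it receives mass $1$. A single set $K$ and a single set $D$ receive the masses
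$$\binom{d+m}{a}\Big/\binom ma\qquad\text{and}\qquad\binom{k+m}{k+a}\Big/\binom ma,$$
respectively. Let $H$ be the binary entropy function. Up to an additive $O(\log b)$, the logarithms of these masses are
$$u(t)=(d+m)\,H\!\left(\frac{tm}{d+m}\right)-mH(t),\qquad v(t)=(k+m)\,H\!\left(\frac{k+tm}{k+m}\right)-mH(t).$$
Here a term with prefactor $0$ is read as $0$.

*Claim.* There is a $t\in[0,1]$ with $u(t)\le xb$ and $v(t)\le yb$.

*Proof of claim.* Let
$$\Delta(t,\rho)=t\log\frac t\rho+(1-t)\log\frac{1-t}{1-\rho}.$$
For all $\rho\in(0,1)$, we have $H(z)\le z\log\frac1\rho+(1-z)\log\frac1{1-\rho}$. Hence, for all $\rho,\sigma\in(0,1)$,
$$u(t)\le d\log\frac1{1-\rho}+m\,\Delta(t,\rho),\qquad v(t)\le k\log\frac1\sigma+m\,\Delta(t,\sigma).$$
Since $k+d+m=b$, it follows for every $\lambda\in[0,1]$ that
$$\lambda u(t)+(1-\lambda)v(t)\le b\cdot\max\{P,Q,E(t)\},\tag{2}$$
where
$$P=\lambda\log\frac1{1-\rho},\qquad Q=(1-\lambda)\log\frac1\sig ma,\qquad E(t)=\lambda\Delta(t,\rho)+(1-\lambda)\Delta(t,\sigma).$$

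The function $E$ is convex, so on an interval it is largest at an endpoint. Table 1 divides $[0,1]$ into six intervals and gives parameters for each of them.

| $[t_0,t_1]$ | $\lambda$ | $\rho$ | $\sigma$ | $P$ | $Q$ | $E(t_0)$ | $E(t_1)$ | $(5-4\lambda)/12$ |
|---|---|---|---|---|---|---|---|---|
| $[0,\,0.14]$ | $1$ | 0.055 | – | 0.0817 | 0 | 0.0817 | 0.0718 | 0.0833 |
| $[0.14,\,0.20]$ | $5/6$ | 0.10 | 0.60 | 0.1267 | 0.1229 | 0.1190 | 0.1339 | 0.1388 |
| $[0.20,\,0.26]$ | $3/4$ | 0.14 | 0.64 | 0.1632 | 0.1610 | 0.1611 | 0.1617 | 0.1666 |
| $[0.26,\,0.36]$ | $2/3$ | 0.18 | 0.67 | 0.1909 | 0.1926 | 0.1880 | 0.1838 | 0.1944 |
| $[0.36,\,0.50]$ | $1/2$ | 0.28 | 0.72 | 0.2370 | 0.2370 | 0.2126 | 0.1553 | 0.2500 |
| $[0.50,\,1]$ | $0$ | – | 0.75 | 0 | 0.4151 | 0.2076 | 0.4151 | 0.4166 |

**Table 1.** Parameters for inequality (2). The values of $P$, $Q$ and $E$ are rounded up, and the last column is rounded down. A dash marks an irrelevant parameter.

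In every row, the values $P$, $Q$, $E(t_0)$ and $E(t_1)$ are at most
$$\frac{5-4\lambda}{12}-0.001=\lambda x+(1-\lambda)y.$$
By (2), every $t\in[0,1]$ therefore satisfies $u(t)\le xb$ or $v(t)\le yb$.

The functions $u$ and $v$ are continuous, so each of these two conditions defines a closed set. The first set contains $0$ because $u(0)=0$, and the second contains $1$ because $v(1)=0$. As the two sets cover the connected interval $[0,1]$, they intersect. This proves the claim.

Use such a $t$ for each pair $(k,d)$, and take all the resulting rectangles together. Every disjoint pair has mass at least $1$. Every set has mass at most $2^{xb}b^{O(1)}$ in the role of $K$, and at most $2^{yb}b^{O(1)}$ in the role of $D$.

Now keep each rectangle of mass $\mu$ independently with probability $\min\{1,b^2\mu\}$. A given disjoint pair stays uncovered with probability at most $e^{-b^2}$.

For a given set $K$, the expected number of kept rectangles containing it is at most $T/6$, where $T=2^{(x+\eta)b}$ and $b$ is large. By Chernoff's bound, this number exceeds $T$ with probability at most $2^{-T}$. The same holds for the sets $D$, with $y$ in place of $x$.

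There are only $2^{O(b)}$ sets and pairs. For large $b$, a union bound therefore yields an $(x+\eta,y+\eta)$-cover. ∎

We fix one such cover. It is a finite object that depends on neither $n$ nor $f$, so it can be part of the program. Exchanging the two families in every rectangle gives a *mirrored* cover with the exponents exchanged. By mixing the two covers, we can handle every split permitted by the structure theorem.

**Lemma 5.3.** Let $\beta\in[\frac13,\frac23]$. Let $\mathcal K$ and $\mathcal D$ be lists of subsets of an $N$-element set with
$$|\mathcal K|\le2^{(1-\beta+o(1))N}\qquad\text{and}\qquad|\mathcal D|\le2^{(\beta+o(1))N}.$$
One can find a disjoint pair in $\mathcal K\times\mathcal D$, or determine that there is none, in deterministic time $2^{(3/4-\eta+o(1))N}$.

*Proof.* Split the ground set into $q=\lceil N/b\rceil$ blocks of size $b$, padding the last block with unused elements. Let $\phi=2-3\beta\in[0,1]$. Use the cover of Lemma 5.2 on $\lfloor\phi q\rfloor$ blocks, and the mirrored cover on the others.

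A *key* is a choice of one rectangle $(\mathcal A_i,\mathcal B_i)$ for each block $i$. It belongs to $K\in\mathcal K$ if, for every $i$, the part of $K$ in block $i$ lies in $\mathcal A_i$. Keys of $D\in\mathcal D$ are defined in the same way with $\mathcal B_i$. By Definition 5.1, the sets $K$ and $D$ share a key exactly if they are disjoint in every block.

The keys of a set form a Cartesian product over the blocks, so they can be listed in polynomial time per key. Each $K$ has $O(2^{x'N})$ keys and each $D$ has $O(2^{y'N})$ keys, where
$$x'=\frac\phi{12}+\frac{5(1-\phi)}{12}-\eta=\beta-\frac14-\eta,\qquad y'=\frac{5\phi}{12}+\frac{1-\phi}{12}-\eta=\frac34-\beta-\eta.$$
Thus each list produces at most $2^{(3/4-\eta+o(1))N}$ keys in total. Store every key together with its set, sort by key, and look for a key produced by both lists. ∎

**Theorem 5.4.** Given the truth table of $f$, a size-optimum De Morgan formula for $f$ can be constructed in deterministic time $O(2^{3N/4})$.

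*Proof.* Run Algorithm 4.1 with $S=W$. By Lemma 2.3, it returns a formula, and by Theorem 3.3, this formula is size-optimum.

Consider one of the polynomially many pairs $(s,j)$. We have $\beta=j/s\in[\frac13,\frac23]$. By Corollary 3.4 with $\kappa=1$, the lists
$$\mathcal K=(K(C))_{C\in\mathcal C_{s,j}}\qquad\text{and}\qquad\mathcal D=(D(G))_{G\in\mathcal G_j}$$
satisfy the assumptions of Lemma 5.3 and can be computed in time $2^{(2/3+o(1))N}$. By Lemma 3.2, their disjoint pairs are exactly the matching pairs. The total running time is $2^{(3/4-\eta+o(1))N}=O(2^{3N/4})$. ∎

## 6. Depth Optimization

We finally consider circuits of two-input AND and OR gates whose inputs are literals. Such a circuit can be unfolded into a De Morgan formula of the same depth, so it suffices to optimize over formulas. In this setting, the output gate already provides a balanced cut.

**Theorem 6.1.** Given the truth table of $f$, a depth-optimum circuit for $f$ can be constructed in deterministic time $O(2^{3N/4})$.

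*Proof.* Depth $0$ is checked directly. We then test the depths $d=1,\dots,\lceil\log W\rceil-1$ in increasing order. If all tests fail, the formula from Lemma 2.3 is depth-optimum.

In each test we have $2^d<W$, so a formula of depth at most $d-1$ has at most $W/2$ leaves. By Observation 2.1, all these formulas can be listed in time $2^{(1/2+o(1))N}$.

Let $\mathcal D$ consist of their error sets. Let $\mathcal K$ consist of the care sets of the admissible contexts $G'\wedge\square$ and $G'\vee\square$, where $G'$ has depth at most $d-1$. By Lemma 3.2, $f$ has a formula of depth at most $d$ if and only if $\mathcal K\times\mathcal D$ contains a disjoint pair. Lemma 5.3 with $\beta=\frac12$ finds such a pair in time $2^{(3/4-\eta+o(1))N}$. ∎

## Conclusions

Exhaustive search is not optimal for formula minimization. Over every finite basis containing AND and OR, a deterministic algorithm saves a factor that is exponential in the length of the truth table. Over the De Morgan basis, both size and depth can be minimized in time $O(2^{3N/4})$. The algorithms use exponential space and large constants, so their interest is theoretical.

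Two questions remain. First, we do not know the best possible exponent. Listing the larger part of a two-way split can already cost $2^{(2/3+o(1))N}$, so a smaller exponent than $2/3$ would need a different approach. Second, our results do not cover the minimization of circuit *size*. The two parts of a general circuit may exchange many bits for each input, whereas Lemma 3.2 relies on a single wire between them.

## References

[1] A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.

[2] J. Alman, B. Li. Kronecker powers, orthogonal vectors, and asymptotic spectra. FOCS 2025.

[3] U. Brenner, A. Hermann, J. Silvanus. Constructing depth-optimum circuits for adders and AND-OR paths. arXiv:2012.05550, 2020.

[4] T. M. Chan, R. Williams. Deterministic APSP, orthogonal vectors, and more: quickly derandomizing Razborov–Smolensky. SODA 2016.

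[5] A. Dürr et al. Faster algorithms for $k$-orthogonal vectors in low dimension. Preprint, 2025.

[6] F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh. Efficient computation of representative families with applications in parameterized and exact algorithms. *J. ACM* 63(4), 2016.

[7] S. Hirahara, R. Ilango, R. Williams. Beating brute force for compression problems. STOC 2024.

[8] R. Ilango. Connecting Perebor conjectures: towards a search to decision reduction for minimizing formulas. CCC 2020.

[9] R. Ilango. The Minimum Formula Size Problem is (ETH) hard. FOCS 2021.

[10] D. E. Knuth. *The Art of Computer Programming*, Vol. 4A, Section 7.1.2. Addison-Wesley, 2011.

[11] S. A. Lozhkin. On the depth of Boolean functions in some bases (in Russian). *Ann. Univ. Sci. Budapest., Sect. Comput.* 4, 1983.

[12] O. B. Lupanov. On the complexity of realizing functions of the algebra of logic by formulas (in Russian). *Problemy Kibernetiki* 3, 1960.

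[13] N. Mazor, R. Pass. The non-uniform Perebor conjecture for time-bounded Kolmogorov complexity is false. ITCS 2024.

[14] J. Nederlof, K. Węgrzycki. Improving Schroeppel and Shamir's algorithm for Subset Sum via orthogonal vectors. STOC 2021.

[15] J. Riordan, C. E. Shannon. The number of two-terminal series-parallel networks. *J. Math. Phys.* 21, 1942.

[16] P. M. Spira. On time-hardware complexity tradeoffs for Boolean functions. 4th Hawaii Symposium on System Sciences, 1971.

[17] B. A. Trakhtenbrot. A survey of Russian approaches to perebor (brute-force search) algorithms. *Annals of the History of Computing* 6(4), 1984.

[18] S. V. Yablonski. On the algorithmic difficulties of synthesizing minimal switching circuits (in Russian). *Problemy Kibernetiki* 2, 1959.

[19] L. Ye. Improved depth-2 linear circuits for disjointness via quenched Lyapunov exponents. arXiv:2603.15565, 2026.
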